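\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Radon transforms between Grassmannians]{Radon transforms between Grassmannians, sharp affine inequalities and stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Radon transform that averages a function over the $k$-dimensional subspaces of an $l$-dimensional subspace of $\R^n$. For all $1\le k<l\le n-1$ we show that it is a contraction from $L^{n/l}$ to $L^{n/k}$, and that all extremals come from ellipsoids. This proves a conjecture of Rubin, whose case $k=1$ is the Busemann--Straus--Grinberg inequality or, equivalently, the sharp endpoint estimate for plane transforms. We also prove that the deficit is comparable to the squared Hellinger distance from the extremals. No symmetrization is used. As in the work of Mar\'in Sola on affine variational functionals, we replace a Euclidean quantity by its minimum over a family of anisotropic ones, and we then differentiate twice within that family.
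\end{abstract}

\maketitle

\section{Introduction}

For $2\le l\le n-1$, the inequality of Busemann, Straus and Grinberg states that
\begin{equation}\label{eq:BSG}
\Big(\int_{G_{n,l}}|K\cap H|^n\,d\sigma(H)\Big)^{1/n}\le\omega_l\Big(\frac{|K|}{\omega_n}\Big)^{l/n}
\end{equation}
for every Borel set $K\subset\R^n$ of finite measure. Here $G_{n,l}$ is the Grassmannian of $l$-dimensional subspaces, $\sigma$ is its rotation-invariant probability measure, and $\omega_l$ is the volume of the unit ball of $\R^l$. The case $l=n-1$ is Busemann's intersection inequality \cite{Bu}. The other dimensions were treated in \cite{BS,Gr}, and we refer to Gardner \cite{Ga} for the passage from convex bodies to Borel sets. Both sides of \eqref{eq:BSG} are invariant under $\SL(n)$, and origin-symmetric ellipsoids give equality.

The same inequality occurs in harmonic analysis. Central projection turns subspaces of $\R^{d+1}$ into affine planes of $\R^d$, and it turns \eqref{eq:BSG} into the endpoint estimate $L^{(d+1)/(j+1)}\to L^{d+1}$ for the $j$-plane transform. Boundedness at this endpoint is due to Oberlin and Stein \cite{OS} for hyperplanes and to Drury \cite{Dy} and Christ \cite{Ch84} in the other cases. The best constant, conjectured by Baernstein and Loss \cite{BL}, and the extremals were determined by Christ \cite{Ch14}, Drouot \cite{Dr14} and Flock \cite{Fl}. Drouot \cite{Dr15} also proved a quantitative form, for $j=d-1$, and for radial functions when $j<d-1$.

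These results concern functions of lines through the origin, or of points. For $1\le k<l\le n-1$, the Radon transform between Grassmannians is
\[
Rf(H)=R_{k,l}f(H)=\int_{G_k(H)}f(E)\,d\sigma_H(E),\qquad H\in G_{n,l},
\]
where $\sigma_H$ is the invariant probability measure on the set $G_k(H)$ of $k$-dimensional subspaces of $H$. Throughout the paper
\[
p=\frac nl,\qquad q=\frac nk,
\]
so that $1<p<q$. Rubin \cite{Ru19} conjectured that the sharp endpoint estimate persists in this generality. In the compact picture the conjecture reads $\|Rf\|_q\le\|f\|_p$. For $k=1$ this is \eqref{eq:BSG}, and the case $l=n-1$ follows from it by duality. To the best of our knowledge, the cases $2\le k<l\le n-2$ have remained open. The known proofs for $k=1$ expand the integer power $q=n$ into a multilinear form and symmetrize, whereas $n/k$ need not be an integer. Gressman \cite{Gs} has developed general criteria for the boundedness of Radon-like operators; they do not give best constants, and we shall not need them.

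Our first result proves the conjecture. Let $\mathcal P$ be the set of positive definite symmetric $n\times n$ matrices of determinant $1$. For $A\in\mathcal P$, let $[A]_E$ be the determinant of the quadratic form $A$ restricted to $E$, computed in an orthonormal basis of $E$. Thus $\omega_k[A]_E^{-1/2}$ is the volume of the section by $E$ of the ellipsoid $\{\langle Ax,x\rangle\le1\}$.

\begin{theorem}\label{thm:main}
Let $1\le k<l\le n-1$. For every real-valued $f\in L^{n/l}(G_{n,k})$,
\begin{equation}\label{eq:main}
\|R_{k,l}f\|_{L^{n/k}(G_{n,l})}\le\|f\|_{L^{n/l}(G_{n,k})}.
\end{equation}
Equality holds if and only if $f(E)=c\,[A]_E^{-l/2}$ a.e., for some $c\in\R$ and $A\in\mathcal P$.
\end{theorem}

We next state the Euclidean form of this result. Let $\mathcal A_{d,i}$ be the set of affine $i$-planes $\zeta$ in $\R^d$, and let $|\zeta|$ be the distance from $\zeta$ to the origin. Writing $\zeta=\zeta_0+x$ with $\zeta_0\in G_{d,i}$ and $x\in\zeta_0^\perp$, we use the measure $d\zeta=dx\,d\sigma(\zeta_0)$. For $i<j$ and $\tau\in\mathcal A_{d,j}$, let $\mathcal RF(\tau)$ be the integral of $F$ over the $i$-planes contained in $\tau$, with respect to the analogous measure. Let $s_m$ be the area of $S^m$.

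\begin{corollary}\label{cor:planes}
Let $0\le i<j\le d-1$. Then
\[
\|\mathcal RF\|_{L^{\frac{d+1}{i+1}}(\mathcal A_{d,j})}\le\big(s_j^{\,d-i}\,s_i^{\,j-d}\,s_d^{\,i-j}\big)^{\frac1{d+1}}\,\|F\|_{L^{\frac{d+1}{j+1}}(\mathcal A_{d,i})}.
\]
Equality holds if and only if $F(\zeta)=c\,J_M(\zeta)^{-(j+1)}(1+|M\zeta|^2)^{-(j+1)/2}$ a.e., where $M$ is an invertible affine map and $J_M(\zeta)$ is the factor by which it multiplies $i$-dimensional volume on $\zeta$.
\end{corollary}

Theorem \ref{thm:main} also determines all the Lebesgue space estimates for $R$, and it implies an inequality on flag manifolds. The exponents in part (ii) below are those of the flag quermassintegrals of Dann, Paouris and Pivovarov \cite{DPP}.

\begin{corollary}\label{cor:flags}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $1\le r,s\le\infty$, with conjugate exponents $r',s'$. Then $R_{k,l}$ is bounded from $L^r$ to $L^s$ if and only if $k/r\le l/s$ and $(n-l)/s'\le(n-k)/r'$. In that case its norm is $1$.
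\item Let $m\ge2$ and $0=k_0<k_1<\dots<k_{m+1}=n$, and put $e_j=k_{j+1}-k_{j-1}$. For nonzero functions $0\le f_j\in L^{n/e_j}(G_{n,k_j})$,
\[
\int\prod_{j=1}^mf_j(E_j)\,d(E_1,\dots,E_m)\le\prod_{j=1}^m\|f_j\|_{n/e_j},
\]
where the integral is taken with respect to the invariant probability measure on flags $E_1\subset\dots\subset E_m$. Equality holds if and only if $f_j=c_j[A]^{-e_j/2}$ a.e. for all $j$, with a common $A\in\mathcal P$.
\end{enumerate}
\end{corollary}

Our second main result gives the exact order of the deficit in \eqref{eq:main}. For $f\ge0$ with $\|f\|_p=1$, let
\[
d(f)=\inf_{A\in\mathcal P}\big\|f^{p/2}-[A]^{-n/4}\big\|_2
\]
be the Hellinger distance from the probability density $f^p$ to the extremal densities.

\begin{theorem}\label{thm:stab}
Let $1\le k<l\le n-1$. There are $c,C>0$, depending only on $n,k,l$, such that
\[
c\,d(f)^2\le1-\|Rf\|_q\le C\,d(f)^2
\]
for every $f\ge0$ with $\|f\|_p=1$.
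\end{theorem}

For $k=1$ this gives a stability estimate for every $j$-plane transform, without the radial symmetry assumed in \cite{Dr15} for $j<d-1$. For comparison, sharp stability of the affine Sobolev inequality was obtained recently in \cite{FLZ1,FLZ2,FLY}. In geometric terms we get the following quantitative form of \eqref{eq:BSG}. Let $\mathcal F_o(K)$ be the infimum of $|K\triangle\mathcal E|/|K|$ over origin-symmetric ellipsoids $\mathcal E$ with $|\mathcal E|=|K|$.

\begin{corollary}\label{cor:sets}
Let $2\le l\le n-1$. There is $c=c(n,l)>0$ such that, for every Borel set $K\subset\R^n$ with $0<|K|<\infty$,
\[
\Big(\int_{G_{n,l}}|K\cap H|^n\,d\sigma(H)\Big)^{1/n}\le\big(1-c\,\mathcal F_o(K)^2\big)\,\omega_l\Big(\frac{|K|}{\omega_n}\Big)^{l/n}.
\]
\end{corollary}

One step of our proofs is a form of the principle used by Mar\'in Sola \cite{MS}, after Haddad, Jim\'enez and Montenegro \cite{HJM} and Nguyen \cite{Ng}. An affine functional is written as a minimum of anisotropic ones, so that the optimizations over functions and over anisotropies can be interchanged. For the quadratic affine energy the anisotropies are the Euclidean structures of $\R^n$ \cite{HL,ST}, and this is the family we use. For $r>p$, each $A\in\mathcal P$ defines a norm $\|f\|_{r,A}$, and an estimate $\|Rf\|_q\le N\|f\|_r$ improves itself to
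\[
\|Rf\|_q\le N\inf_{A\in\mathcal P}\|f\|_{r,A}.
\]
An almost extremal function must therefore be almost in its optimal position. We then keep the function fixed, move the Euclidean structure, and compute a Laplacian in the variable $A$. What remains is a weighted $L^2$ norm of the tensor
\begin{equation}\label{eq:T}
Tf(H)=\int_{G_k(H)}f(E)\Big(P_E-\frac klP_H\Big)\,d\sigma_H(E),
\end{equation}
where $P_E$ is the orthogonal projection onto $E$. Finally, $Rf$ is recovered from $Tf$, up to a constant, by a singular integral. A continuity argument in $r$ replaces both an a priori bound and the existence of extremals.

Testing a second variation in the directions of the symmetry group, after balancing the function, goes back to Hersch \cite{He} and is the basis of the method of Frank and Lieb \cite{FL} for conformally invariant inequalities. Hang and Yang \cite{HY} observed in that setting that subcritical extremals are automatically balanced. The harmonicity of $A\mapsto[A]_E^{-n/2}$, which we verify directly, is a property of Furstenberg's Poisson kernel \cite{Fu}.

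Section \ref{sec:prelim} contains the background on Grassmannians and the anisotropic norms. In Section \ref{sec:var} we vary the Euclidean structure and study the tensor $Tf$. Inequality \eqref{eq:main} is proved in Section \ref{sec:ineq}, and Theorem \ref{thm:stab} and the equality cases in Section \ref{sec:stab}. The three corollaries are derived in Section \ref{sec:cor}.

\section{Background and preliminaries}\label{sec:prelim}

We fix $1\le k<l\le n-1$. Integrals and norms over Grassmannians are taken with respect to $\sigma$. Matrices carry the Hilbert--Schmidt inner product, and $\mathcal S$ is the space of symmetric $n\times n$ matrices of trace zero. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $n,k,l$. We write $a\asymp b$ if $ca\le b\le Ca$.

\subsection{Grassmannians}
Let $\sigma^E$ be the invariant probability measure on $\{H\in G_{n,l}:H\supset E\}$. The manifold of flags $E\subset H$ carries a unique rotation-invariant probability measure, so
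\begin{equation}\label{eq:fubini}
d\sigma_H(E)\,d\sigma(H)=d\sigma^E(H)\,d\sigma(E).
\end{equation}
In particular $\int Rf=\int f$, and $R$ is a contraction on every $L^r$.

For $g\in\SL(n)$, let $|g|_E=[g^{\mathrm T}g]_E^{1/2}$ be the factor by which $g$ multiplies volume on $E$. Then $|g'g|_E=|g'|_{gE}\,|g|_E$. The tangent space of $G_{n,k}$ at $E$ is $\operatorname{Hom}(E,\R^n/E)$, so the Jacobian of $E\mapsto gE$ is $|g|_E^{-(n-k)}|g|_E^{-k}$. The same computation applies to $g:H\to gH$. This gives the formulas of Furstenberg and Tzkoni \cite{FT}:
\begin{equation}\label{eq:jac}
\int\varphi(gE)\,|g|_E^{-n}\,d\sigma(E)=\int\varphi\,d\sigma,\qquad
\int_{G_k(H)}\varphi(gE)\,|g|_E^{-l}\,|g|_H^{k}\,d\sigma_H(E)=R\varphi(gH).
\end{equation}
The first formula holds on $G_{n,l}$ as well.

For a subspace $E$ of any dimension, put $\Phi_E=P_E-\frac{\dim E}nI\in\mathcal S$. For $B\in\mathcal S$, put $b_B(E)=\log[e^B]_E$. The symbols $\nabla$ and $\Delta$ will always denote the gradient and the Laplacian in the variable $B\in\mathcal S$, \emph{evaluated at $B=0$}. Expanding the determinant gives
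\[
b_B(E)=\langle B,P_E\rangle+\tfrac12|(I-P_E)BP_E|^2+O(|B|^3).
\]
Summing over an orthonormal basis of $\mathcal S$ adapted to $E\oplus E^\perp$, we obtain, for $E\in G_{n,k}$,
\begin{equation}\label{eq:b}
\nabla b(E)=\Phi_E,\qquad|\Phi_E|^2=\kappa:=\frac{k(n-k)}n,\qquad\Delta b(E)=\frac{k(n-k)}2=\frac n2\,\kappa.
\end{equation}

\subsection{Anisotropic norms}
For $r\ge1$ and $A\in\mathcal P$, define
\[
\|f\|_{r,A}=\big\|f\,[A]^{(l-n/r)/2}\big\|_r.
\]
Thus $\|f\|_{r,I}=\|f\|_r$, and $\|f\|_{p,A}=\|f\|_p$ for every $A$. To relate these norms to \cite{MS}, let $k=1$, $r=(n+2)/l$ and $f=\rho_K^l$, where $\rho_K$ is the radial function of a symmetric star body $K$. Then $\|f\|_{r,A}^r$ is a multiple of $\int_K\langle Ax,x\rangle\,dx$, and $\inf_A\|f\|_{r,A}\ge\|f\|_p$ is the $L_2$ Busemann--Petty centroid inequality.

\begin{lemma}\label{lem:inv}
Let $f\ge0$ and $g\in\SL(n)$, and set $f_g(E)=f(gE)\,|g|_E^{-l}$ and $A=(gg^{\mathrm T})^{-1}$. Then
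\[
\|Rf_g\|_q=\|Rf\|_q,\qquad\|f_g\|_r=\|f\|_{r,A},\qquad\|f_g^{p/2}-1\|_2=\big\|f^{p/2}-[A]^{-n/4}\big\|_2.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:jac}, $Rf_g(H)=|g|_H^{-k}Rf(gH)$. The first identity follows because $kq=n$. For the other two, substitute $E'=gE$ by means of \eqref{eq:jac} and use $|g|_E=[A]_{gE}^{-1/2}$.
\end{proof}

Every $A\in\mathcal P$ arises in this way. For $0\le f\in L^r\setminus\{0\}$ we write
\[
m_r(f)=\frac{\int f(E)^r\,\Phi_E\,d\sigma(E)}{\int f^r\,d\sigma}\in\mathcal S,\qquad\text{so that }|m_r(f)|^2\le\kappa.
\]
The following choice of position is known in statistics (see \cite{Ty} for $k=1$). We include a proof.

\begin{lemma}\label{lem:pos}
If $f\ge0$ and $\|f\|_p=1$, there is $g\in\SL(n)$ with $m_p(f_g)=0$.
\end{lemma}

\begin{proof}
Let $d\mu=f^p\,d\sigma$. We claim that $\Psi(A)=\int\log[A]_E\,d\mu(E)$ attains its minimum on $\mathcal P$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $A$, let $\Lambda=\log(\lambda_1/\lambda_n)$, and let $F$ be spanned by eigenvectors for $\lambda_1,\dots,\lambda_k$. The partial sums of the numbers $\log\lambda_i$ form a concave sequence that vanishes at both ends. Hence $\log(\lambda_1\cdots\lambda_k)\ge\frac1{n-1}\log\lambda_1\ge\Lambda/n^2$. By the Cauchy--Binet formula,
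\[
[A]_E\ge e^{\Lambda/n^2}[P_F]_E,\qquad\text{and in any case}\qquad[A]_E\ge\lambda_n^k\ge e^{-k\Lambda}.
\]
The measure $\sigma\{E:[P_F]_E<\eta\}$ does not depend on $F$ and tends to $0$ with $\eta$. By absolute continuity, we can fix $\eta\in(0,1)$ so that these sets have $\mu$-measure at most $1/(4n^3)$ for every $F$. Then $\Psi(A)\ge\Lambda/(4n^2)+\log\eta$, and the claim follows.

Let $A=(gg^{\mathrm T})^{-1}$ be a minimizer. By \eqref{eq:jac}, $f_g^p\,d\sigma$ is the image of $\mu$ under $g^{-1}$. Therefore
\[
\int b_B\,f_g^p\,d\sigma=\Psi\big((g^{-1})^{\mathrm T}e^Bg^{-1}\big)-\Psi(A)\ge0\qquad\text{for all }B\in\mathcal S.
\]
The gradient of the left-hand side at $B=0$ vanishes, and by \eqref{eq:b} it equals $m_p(f_g)$.
\end{proof}

\subsection{Elementary estimates}
For $r>1$ and $t\ge0$, let
\[
\beta_r(t)=t^r-1-r(t-1),\qquad\Theta_r(t)=t^2(1+t)^{r-2}.
\]
Comparing the behavior at $t=1$ and at infinity, we see that, with constants depending on $r$,
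\begin{equation}\label{eq:equiv}
\beta_r(t)\asymp\Theta_r(|t-1|)\asymp(t^{r/2}-1)^2.
\end{equation}
The function $\Theta_r(t)/t$ is increasing.

Let $\mathcal B$ be the closed unit ball of $\mathcal S$. We call a family of functions $W:\mathcal B\to[0,\infty)$ \emph{tame} if each member is either positive or identically zero, and $|\partial^\alpha W|\le LW$ for $|\alpha|\le4$, with one constant $L$. For fixed $t\in\R$, the functions $B\mapsto e^{t\,b_B(E)}$ form a tame family. Products, fixed positive powers, and integrals against nonnegative measures preserve tameness. The logarithms of the positive members of a tame family have uniformly bounded derivatives of orders $1$ to $4$.

\begin{lemma}\label{lem:calc}
Let $D\ge0$ be of class $C^4$ on $\mathcal B$. Suppose that $D(0)\le L$ and that the derivatives of $D$ of orders $2$ and $4$ are bounded by $L>0$. Then
\[
|\nabla D|\le C\sqrt{LD(0)}\qquad\text{and}\qquad-\Delta D\le C\sqrt{LD(0)}.
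\]
\end{lemma}

\begin{proof}
For a unit vector $e$ and $0<t\le1$, Taylor's formula gives
\[
0\le D(0)\pm t\,\partial_eD(0)+CLt^2,\qquad0\le D(te)+D(-te)\le2D(0)+t^2\partial_e^2D(0)+CLt^4.
\]
Take $t=(D(0)/L)^{1/2}$ in the first inequality and $t=(D(0)/L)^{1/4}$ in the second. If $D(0)=0$, let $t\to0$.
\end{proof}

\section{Variation of the Euclidean structure}\label{sec:var}

Let $0\le f\in L^1(G_{n,k})$ be nonzero, and assume that $h=Rf$ belongs to $L^q$. The tensor $Tf$ of \eqref{eq:T} takes values in $\mathcal S$ and satisfies
\begin{equation}\label{eq:Tprop}
|Tf|\le\sqrt k\,h,\qquad\langle Tf(H),\Phi_H\rangle=0.
\end{equation}
Indeed, for $E\subset H$ the matrix $P_E-\frac klP_H$ has squared norm $k-k^2/l$ and is orthogonal to both $I$ and $P_H$. With the convention that the integrand is zero where $h=0$, we set
\[
\mathcal T(f)=\frac{\int h^{q-2}|Tf|^2\,d\sigma}{\int h^q\,d\sigma}.
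\]
For $B\in\mathcal S$, and for those $r>1$ for which $f\in L^r$, consider
\begin{equation}\label{eq:uvz}
\begin{gathered}
u(B)=\log\big\|R\big(fe^{-lb_B/2}\big)\big\|_q,\qquad z_r(B)=\log\|f\|_{r,e^B},\\
v_r(B)=\log\big\|fe^{-lb_B/2}\big\|_{r,e^B}=\frac1r\log\int f^re^{-nb_B/2}\,d\sigma.
\end{gathered}
\end{equation}
As $f$ varies, the exponentials of these functions form tame families. This also justifies differentiation under the integral signs below.

\begin{lemma}\label{lem:der}
With this notation,
\begin{gather}
\nabla z_r=\frac12\Big(l-\frac nr\Big)m_r(f),\qquad\nabla v_r=-\frac n{2r}\,m_r(f),\qquad\Delta v_r=-r|\nabla v_r|^2,\label{eq:der1}\\
\Delta u+q|\nabla u|^2=\frac{(q-1)\,l^2}4\,\mathcal T(f).\label{eq:der2}
\end{gather}
\end{lemma}

\begin{proof}
The two gradients follow from \eqref{eq:b}. The same formulas give
\begin{equation}\label{eq:harm}
\Delta e^{-tb(E)/2}=-\tfrac14\,t(n-t)\,\kappa\qquad(t\in\R,\ E\in G_{n,k}).
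\end{equation}
For $t=n$ this shows that $\Delta e^{rv_r}=0$, which is the last identity in \eqref{eq:der1}.

Fix $H$ with $0<h(H)<\infty$, and let $w(B)=R(fe^{-lb_B/2})(H)$. Since $\Phi_E=\frac kl\Phi_H+(P_E-\frac klP_H)$, formulas \eqref{eq:b} and \eqref{eq:harm} give
\[
\nabla w=-\frac k2\,h\,\Phi_H-\frac l2\,Tf,\qquad\Delta w=-\frac{l(n-l)\,k(n-k)}{4n}\,h.
\]
Now use \eqref{eq:Tprop}, $|\Phi_H|^2=l(n-l)/n$ and $q-1=(n-k)/k$. We get
\begin{align*}
\frac1q\,\Delta(w^q)&=h^{q-1}\Delta w+(q-1)h^{q-2}|\nabla w|^2\\
&=h^q\Big(-\frac{l(n-l)k(n-k)}{4n}+\frac{n-k}k\cdot\frac{k^2}4\cdot\frac{l(n-l)}n\Big)+\frac{(q-1)l^2}4\,h^{q-2}|Tf|^2.
\end{align*}
The expression in parentheses is zero. If $h(H)=0$, then $w$ vanishes identically. Integrating over $H$ gives the value of $\frac1q\Delta e^{qu}=e^{qu(0)}(\Delta u+q|\nabla u|^2)$, and \eqref{eq:der2} follows.
\end{proof}

The next lemma is where the assumption $k<l$ is used.

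\begin{lemma}\label{lem:sing}
There is a linear operator $S$, taking $\mathcal S$-valued functions on $G_{n,l}$ to scalar functions and bounded on $L^r$ for every $1<r<\infty$, such that
\[
Rf-\int f\,d\sigma=S(Tf)
\]
whenever $f\in L^1(G_{n,k})$ and $Tf\in L^r$ for some $r>1$.
\end{lemma}

\begin{proof}
Identify the tangent space of $G_{n,l}$ at $H$ with the matrices $X$ such that $X=(I-P_H)XP_H$. For an antisymmetric matrix $\Omega$, the flow $H\mapsto e^{t\Omega}H$ is generated by the vector field $V_\Omega(H)=(I-P_H)\Omega P_H$.

Fix $E\in G_{n,k}$. The matrix $(I-P_E)\Omega(I-P_E)$ generates rotations that fix $E$ and therefore preserve $\sigma^E$. At a point $H\supset E$, its vector field equals $(I-P_H)\Omega(P_H-P_E)$. Hence, for every $\varphi\in C^\infty(G_{n,l})$,
\[
\int d\varphi_H\big((I-P_H)\,\Omega\,(P_H-P_E)\big)\,d\sigma^E(H)=0.
\]
Multiply by $f(E)$, integrate over $E$, and apply \eqref{eq:fubini}. Since $P_H-P_E=(1-\frac kl)P_H-(P_E-\frac klP_H)$, the result is
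\begin{equation}\label{eq:div}
\Big(1-\frac kl\Big)\int Rf\;V_\Omega\varphi\,d\sigma=\int d\varphi_H\big((I-P_H)\,\Omega\,Tf(H)\,P_H\big)\,d\sigma(H).
\end{equation}

Let $(\Omega_\alpha)$ be an orthonormal basis of the antisymmetric matrices. The operator $\mathcal L=\sum_\alpha V_{\Omega_\alpha}^2$ is a multiple of the Laplace--Beltrami operator of $G_{n,l}$. For smooth $w$, apply \eqref{eq:div} with $\Omega=\Omega_\alpha$ and $\varphi=V_{\Omega_\alpha}w$, and sum over $\alpha$. We obtain
\[
\int Rf\;\mathcal Lw\,d\sigma=\int\langle Tf,\mathcal Dw\rangle\,d\sigma,
\]
where $\mathcal D$ is an $\mathcal S$-valued differential operator of order two, with smooth coefficients that do not depend on $f$.

For smooth $\psi$, let $w_\psi$ be the solution of $\mathcal Lw=\psi-\int\psi$ with mean zero. The Calder\'on--Zygmund inequality on a compact connected manifold states that $\|w_\psi\|_{W^{2,r}}\le C_r\|\psi\|_r$ for $1<r<\infty$ (see \cite[Chapter 9]{GT}). Thus $\psi\mapsto\mathcal Dw_\psi$ is bounded on each of these spaces $L^r$. Its adjoint $S$ has the required properties, because
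\[
\int\Big(Rf-\int f\Big)\psi=\int Rf\;\mathcal Lw_\psi=\int\langle Tf,\mathcal Dw_\psi\rangle.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:gap}
There is $C_1=C_1(n,k,l)$ such that, for every nonzero $0\le f\in L^1$ with $Rf\in L^q$,
\[
1-\Big(\frac{\|f\|_1}{\|Rf\|_q}\Big)^q\le C_1\,\mathcal T(f).
\]
\end{proposition}

\begin{proof}
We may assume $\|f\|_1=1$. Write $h=Rf$, $Y=Tf$ and $\Theta=\Theta_q$. Then $Y\in L^q$ by \eqref{eq:Tprop}, and $h-1=SY$ by Lemma \ref{lem:sing}. We first show that
\begin{equation}\label{eq:modular}
\int\Theta(|h-1|)\le C\int\Theta(|Y|).
\end{equation}
If $q\ge2$, then $\Theta(t)\asymp t^2+t^q$, and \eqref{eq:modular} follows from the boundedness of $S$ on $L^2$ and $L^q$. If $q<2$, then $\Theta(t)\asymp\min\{t^2,t^q\}$. In that case write $Y=Y'+Y''$ with $Y'=Y\chi_{\{|Y|\le1\}}$. Then $\Theta(|SY|)\le C(|SY'|^2+|SY''|^q)$, and the same two bounds on $S$ give \eqref{eq:modular}.

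Let $0<\eta<1$. At points where $|Y|\le\eta|h-1|$, we have $\Theta(|Y|)\le\eta\,\Theta(|h-1|)$. At the other points, $|h-1|<|Y|/\eta\le\sqrt k\,h/\eta$. This gives $h\le(1+|Y|)/\eta$ and $1\le(1+\sqrt k/\eta)h$, so $1+|Y|$ and $h$ are comparable there, with constants depending on $\eta$. Therefore
\[
\Theta(|Y|)\le\eta\,\Theta(|h-1|)+C_\eta\,h^{q-2}|Y|^2
\]
everywhere. The left-hand side of \eqref{eq:modular} is finite, so for small $\eta$ the first term can be absorbed. By \eqref{eq:equiv},
\[
\|h\|_q^q-1=\int\beta_q(h)\le C\int\Theta(|h-1|)\le C_1\int h^{q-2}|Y|^2.
\]
It remains to divide by $\|h\|_q^q$.
\end{proof}

\section{The sharp inequality}\label{sec:ineq}

For $p<r\le q$, let $N(r)$ be the supremum of $\|Rf\|_q/\|f\|_r$ over bounded nonzero functions $f\ge0$. We know that $N(q)=1$, but at this point $N(r)$ could be infinite for $r<q$. The following proposition lets us lower $r$ step by step.

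\begin{proposition}\label{prop:step}
Let $p<r\le s\le q$ and $\vartheta=\dfrac{1/r-1/s}{1/p-1/r}$. If $N(s)<\infty$ and $C_1k\vartheta^2<1$, then
\[
N(r)^q\le\big(1-C_1k\vartheta^2\big)^{-1}.
\]
\end{proposition}

\begin{proof}
In this proof, constants may also depend on $r$ and $s$. Fix $\varepsilon>0$, and let $N_\varepsilon$ be the supremum of $\|Rf\|_q/(\|f\|_r+\varepsilon\|f\|_s)$ over bounded nonzero $f\ge0$. It is positive and at most $N(s)/\varepsilon$. Applying the definition to the functions $f_g$ of Lemma \ref{lem:inv}, we obtain
\begin{equation}\label{eq:envelope}
\|Rf\|_q\le N_\varepsilon\inf_{A\in\mathcal P}\big(\|f\|_{r,A}+\varepsilon\|f\|_{s,A}\big)
\end{equation}
for every bounded $f\ge0$.

Choose an almost extremal $f$, so that
\begin{equation}\label{eq:almost}
\|Rf\|_q=e^{-\delta}N_\varepsilon\big(\|f\|_r+\varepsilon\|f\|_s\big)
\end{equation}
with $\delta\in[0,1]$ as small as we wish. With the notation \eqref{eq:uvz}, put
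\[
z=\log\big(e^{z_r}+\varepsilon e^{z_s}\big),\qquad v=\log\big(e^{v_r}+\varepsilon e^{v_s}\big).
\]
Applying \eqref{eq:envelope} with $A=e^B$, first to $f$ and then to $fe^{-lb_B/2}$, we see that the functions
\[
B\mapsto\log N_\varepsilon+z(B)-u(0)\qquad\text{and}\qquad B\mapsto\log N_\varepsilon+v(B)-u(B)
\]
are nonnegative. Both equal $\delta$ at $B=0$. By tameness, the derivatives of $u$, $v$ and $z$ of orders $1$ to $4$ are bounded on $\mathcal B$ independently of $f$. Lemma \ref{lem:calc} therefore gives
\begin{equation}\label{eq:conditions}
|\nabla z|\le C\sqrt\delta,\qquad|\nabla u-\nabla v|\le C\sqrt\delta,\qquad\Delta u\le\Delta v+C\sqrt\delta.
\end{equation}

We now estimate $\Delta v$ and $\nabla v$. By \eqref{eq:der1}, $\Delta e^{v_r}=(1-r)|\nabla v_r|^2e^{v_r(0)}\le0$, and the same holds for $s$. Hence $\Delta e^v\le0$, and so $\Delta v\le0$. Next, let $a=n/r$, $a'=n/s$ and $\theta=\|f\|_r/(\|f\|_r+\varepsilon\|f\|_s)$, and note that $\vartheta=(a-a')/(l-a)$. Again by \eqref{eq:der1},
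\begin{align*}
2\nabla z&=\theta(l-a)\,m_r(f)+(1-\theta)(l-a')\,m_s(f),\\
2\nabla v&=-\theta a\,m_r(f)-(1-\theta)\,a'\,m_s(f).
\end{align*}
Eliminating $m_r(f)$, we find
\[
\nabla v+\frac a{l-a}\,\nabla z=\frac{(1-\theta)\,l\vartheta}2\,m_s(f).
\]
Thus $|\nabla v|\le\frac12l\vartheta\sqrt\kappa+C\sqrt\delta$. Combining these estimates with \eqref{eq:der2} and \eqref{eq:conditions} yields
\[
\frac{(q-1)l^2}4\,\mathcal T(f)=\Delta u+q|\nabla u|^2\le\frac{q\,l^2\vartheta^2\kappa}4+C\sqrt\delta.
\]
Since $q\kappa/(q-1)=k$, this reads $\mathcal T(f)\le k\vartheta^2+C\sqrt\delta$.

By \eqref{eq:almost} and $\|f\|_1\le\|f\|_r$, we have $\|f\|_1/\|Rf\|_q\le e^\delta/N_\varepsilon$. Proposition \ref{prop:gap} now gives
\[
1-C_1k\vartheta^2-C\sqrt\delta\le e^{q\delta}N_\varepsilon^{-q}.
\]
Letting $\delta\to0$, we get $N_\varepsilon^q\le(1-C_1k\vartheta^2)^{-1}$. This bound does not depend on $\varepsilon$, and the claim follows as $\varepsilon\to0$.
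\end{proof}

\begin{proof}[Proof of inequality \eqref{eq:main}]
Fix $\vartheta_0>0$ with $C_1k\vartheta_0^2<1$, and define $r_j$ by
\[
\frac1p-\frac1{r_j}=(1+\vartheta_0)^{-j}\Big(\frac1p-\frac1q\Big),\qquad j\ge0.
\]
Then $r_0=q$ and $r_j$ decreases to $p$. For $s=r_j$ and $r=r_{j+1}$ we have $\vartheta=\vartheta_0$, so Proposition \ref{prop:step} shows by induction that every $N(r_j)$ is finite. Applying it once more with $r=s=r_j$, for which $\vartheta=0$, we obtain $N(r_j)\le1$. Letting $j\to\infty$ proves \eqref{eq:main} for bounded $f\ge0$. The general case follows from monotone convergence and $|Rf|\le R|f|$.
\end{proof}

\section{Stability of the sharp inequality}\label{sec:stab}

We now repeat the argument at the critical exponent. The additional point is that the error terms in Lemma \ref{lem:calc} are small when $f$ is close to a constant.

\begin{lemma}\label{lem:small}
Let $f\ge0$, $\|f\|_p=1$ and $\varepsilon=(1-\|f\|_1)^{1/2}$. The derivatives of $D=v_p-u$ of orders $1$ to $4$ are bounded on $\mathcal B$ by $C\varepsilon^2$.
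\end{lemma}

\begin{proof}
By tameness these derivatives are bounded by a constant, so we may assume that $\varepsilon$ is small. We write $O(t)$ for a function of $B$ whose norm in $C^4(\mathcal B)$ is at most $Ct$. By the normalization and \eqref{eq:equiv},
\begin{equation}\label{eq:eps}
\int\beta_p(f)=p\varepsilon^2,\qquad a_1:=\|f-1\|_1\le2\|(1-f)_+\|_2\le C\varepsilon,\qquad\int\beta_p(1+|f-1|)\le C\varepsilon^2.
\end{equation}
Let $\varrho=R|f-1|$. Inequality \eqref{eq:main} for $1+|f-1|$ gives
\begin{equation}\label{eq:rho}
\int\beta_q(1+\varrho)=\|1+\varrho\|_q^q-1-qa_1\le\big(1+pa_1+C\varepsilon^2\big)^{q/p}-1-qa_1\le C\varepsilon^2.
\end{equation}

Define
\[
a(B)=\int(f-1)\,e^{-nb_B/2}\,d\sigma,\qquad h_B(H)=\int_{G_k(H)}f(E)\,e^{(kb_B(H)-lb_B(E))/2}\,d\sigma_H(E).
\]
By \eqref{eq:jac} with $g=e^{B/2}$, the weights in these two integrals are probability densities, and so is $e^{-nb_B/2}$ on $G_{n,l}$. Moreover $h_B(H)=R(f\circ g^{-1})(gH)$, whence $\int h_B\,e^{-nb_B/2}\,d\sigma=1+a(B)$. Therefore
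\begin{equation}\label{eq:expand}
e^{pv_p}=1+pa+\int\beta_p(f)\,e^{-nb_B/2}\,d\sigma,\qquad e^{qu}=1+qa+\int\beta_q(h_B)\,e^{-nb_B/2}\,d\sigma.
\end{equation}
By \eqref{eq:eps}, $a=O(\varepsilon)$ and the first integral in \eqref{eq:expand} is $O(\varepsilon^2)$.

For the second integral, fix $H$. We have $h_B(H)-1=O(\varrho(H))$, and the functions $B\mapsto h_B(H)$ are tame. If $\varrho(H)\le c$, with $c$ so small that $|h_B(H)-1|\le\frac12$ on $\mathcal B$, then $\beta_q(h_B)=O(\varrho^2)$, because $\beta_q(t)/(t-1)^2$ is smooth on $[\frac12,\frac32]$. If $\varrho(H)>c$, tameness gives $\beta_q(h_B)=O((1+\varrho)^q)$. In both cases $\beta_q(h_B)=O(\beta_q(1+\varrho))$. By \eqref{eq:rho}, the second integral in \eqref{eq:expand} is also $O(\varepsilon^2)$.

Taking logarithms in \eqref{eq:expand}, we obtain $v_p=a+O(\varepsilon^2)$ and $u=a+O(\varepsilon^2)$.
\end{proof}

\begin{proposition}\label{prop:balanced}
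If $f\ge0$, $\|f\|_p=1$ and $m_p(f)=0$, then $\|f^{p/2}-1\|_2^2\le C\,(1-\|Rf\|_q)$.
\end{proposition}

\begin{proof}
Let $\varepsilon$ and $D$ be as in Lemma \ref{lem:small}, and let $\delta=D(0)=-\log\|Rf\|_q$. By \eqref{eq:eps} and \eqref{eq:equiv}, $\|f^{p/2}-1\|_2^2\asymp\varepsilon^2$. Since $\varepsilon\le1$ and $1-e^{-\delta}\ge\frac12\min\{\delta,1\}$, it suffices to prove that $\varepsilon^2\le C\delta$. We may therefore assume $\delta<\varepsilon^2$.

Inequality \eqref{eq:main} for $fe^{-lb_B/2}$ shows that $D\ge0$. By \eqref{eq:der1} and $m_p(f)=0$, we have $\nabla v_p=0$ and $\Delta v_p=0$. Lemmas \ref{lem:calc} and \ref{lem:small} then give
\[
|\nabla u|\le C\varepsilon\sqrt\delta,\qquad\Delta u\le C\varepsilon\sqrt\delta.
\]
Hence $\mathcal T(f)\le C\varepsilon\sqrt\delta$ by \eqref{eq:der2}. As $\|f\|_1/\|Rf\|_q=(1-\varepsilon^2)e^\delta$, Proposition \ref{prop:gap} yields
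\[
\varepsilon^2-(e^{q\delta}-1)\le1-(1-\varepsilon^2)^qe^{q\delta}\le C\varepsilon\sqrt\delta.
\]
Thus $\varepsilon^2\le C\delta+C\varepsilon\sqrt\delta$, which implies $\varepsilon^2\le C\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
By Lemma \ref{lem:inv}, $d(f)=\inf_g\|f_g^{p/2}-1\|_2$, while $\|f_g\|_p$ and $\|Rf_g\|_q$ do not depend on $g\in\SL(n)$. The lower bound is Proposition \ref{prop:balanced} applied to $f_g$, with $g$ given by Lemma \ref{lem:pos}. For the upper bound, \eqref{eq:equiv} shows that, for every $g$,
\[
1-\|Rf\|_q\le1-\|Rf_g\|_1=\frac1p\int\beta_p(f_g)\le C\|f_g^{p/2}-1\|_2^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the equality cases in Theorem \ref{thm:main}]
Constants give equality, and by Lemma \ref{lem:inv} so do the functions $c\,[A]^{-l/2}$. Conversely, let $f$ be an extremal with $\|f\|_p=1$. Then $|f|$ is an extremal and $|Rf|=R|f|$ a.e. By Lemma \ref{lem:pos} and Proposition \ref{prop:balanced}, $|f|_g=1$ for some $g$. By Lemma \ref{lem:inv}, this means that $|f|=[A]^{-l/2}$ for some $A\in\mathcal P$.

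Let $\chi$ be the sign of $f$. For a.e. $H$, the function $\chi$ is a.e. constant on $G_k(H)$. Since $\int_{G_k(H)}P_E\,d\sigma_H=\frac klP_H$, it follows that $T\chi=0$. By Lemma \ref{lem:sing}, $R\chi$ is constant, and hence so is $\chi$.
\end{proof}

\section{Planes, flags and sections}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:planes}]
Let $n=d+1$, $k=i+1$ and $l=j+1$. For an affine plane $\zeta\subset\R^d$, let $E_\zeta$ be the linear span of $\zeta\times\{1\}$. This identifies $\mathcal A_{d,i}$ with a subset of $G_{n,k}$ of full measure, and
\begin{equation}\label{eq:gnomonic}
d\sigma(E_\zeta)=\frac{s_i}{s_d}\,(1+|\zeta|^2)^{-(d+1)/2}\,d\zeta.
\end{equation}
Indeed, both sides are probability measures invariant under $\mathrm O(d)$, which acts transitively on the level sets of $|\zeta|$. Under both of them, $|P_{E_\zeta}e_{d+1}|^2=(1+|\zeta|^2)^{-1}$ has the beta distribution with parameters $\frac{i+1}2$ and $\frac{d-i}2$.

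For $\tau\in\mathcal A_{d,j}$, the set $\tau\times\{1\}$ is a hyperplane of $E_\tau$ at distance $(1+|\tau|^2)^{1/2}$ from the origin. We apply \eqref{eq:gnomonic} inside $E_\tau$, after rescaling by this distance. For $f(E_\zeta)=(1+|\zeta|^2)^{(j+1)/2}F(\zeta)$, this gives
\[
Rf(E_\tau)=\frac{s_i}{s_j}\,(1+|\tau|^2)^{(i+1)/2}\,\mathcal RF(\tau).
\]
Consequently
\[
\|f\|_p^p=\frac{s_i}{s_d}\,\|F\|_p^p,\qquad\|Rf\|_q^q=\frac{s_j}{s_d}\Big(\frac{s_i}{s_j}\Big)^q\|\mathcal RF\|_q^q,
\]
and \eqref{eq:main} becomes the stated inequality.

Up to a constant factor, the positive definite quadratic forms $A$ on $\R^d\times\R$ are those of the form $|M_0x+ty|^2+t^2$, with $M_0$ invertible and $y\in\R^d$. Let $Mx=M_0x+y$. Computing Gram determinants gives $(1+|\zeta|^2)[A]_{E_\zeta}=J_M(\zeta)^2(1+|M\zeta|^2)$. The equality cases now follow from Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flags}]
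(i) The two conditions say that $(1/r,1/s)$ lies on or above the broken line through $(0,0)$, $(l/n,k/n)$ and $(1,1)$. At these three points $R$ is a contraction. By the Riesz--Thorin theorem and H\"older's inequality, it is a contraction in the whole region, and the norm is $1$ because $R1=1$.

For the necessity, fix $H_0\in G_{n,l}$ and let $f$ be the indicator function of $\{E:|(I-P_{H_0})P_E|\le t\}$, with $t$ small. This set lies within distance $Ct$ of the submanifold $G_k(H_0)$, whose codimension is $k(n-l)$. Hence $\|f\|_r\le Ct^{k(n-l)/r}$. On the other hand, $Rf=1$ on $\{H:|(I-P_{H_0})P_H|\le t\}$, which has measure at least $ct^{l(n-l)}$. Letting $t\to0$, we get $k/r\le l/s$. After passing to orthogonal complements, the adjoint of $R_{k,l}$ is $R_{n-l,n-k}$, and the second condition is the first one for this operator.

(ii) Let $F_1=f_1$ and $F_{j+1}=f_{j+1}\,R_{k_j,k_{j+1}}F_j$. The integral over flags equals $\|F_m\|_1$. By H\"older's inequality and Theorem \ref{thm:main},
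\[
\|F_{j+1}\|_{n/k_{j+2}}\le\|f_{j+1}\|_{n/e_{j+1}}\,\|R_{k_j,k_{j+1}}F_j\|_{n/k_j}\le\|f_{j+1}\|_{n/e_{j+1}}\,\|F_j\|_{n/k_{j+1}}.
\]
Iterating proves the inequality. Equality forces $f_1=c_1[A]^{-k_2/2}$ for some $A\in\mathcal P$. By \eqref{eq:jac}, $R_{k_j,k_{j+1}}[A]^{-k_{j+1}/2}=[A]^{-k_j/2}$. The equality case of H\"older's inequality then determines $f_2,\dots,f_m$ in turn, and these functions give equality at every step.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
Let $k=1$, so that $q=n$, and assume $|K|=\omega_n$. For a unit vector $\xi$, define
\[
f(\R\xi)=\rho(\xi)^l=\frac l2\int_\R\chi_K(t\xi)\,|t|^{l-1}\,dt,\qquad K'=\{t\xi:|\xi|=1,\ |t|\le\rho(\xi)\}.
\]
In polar coordinates, $Rf(H)=|K\cap H|/\omega_l$ and $|K'|=\omega_n\|f\|_p^p$. On almost every line through the origin, $\int(\chi_K-\chi_{K'})(t\xi)\,|t|^{l-1}\,dt=0$. Hence
\[
\gamma\,\omega_n:=|K|-|K'|=\int_{K\triangle K'}\Big|1-\Big(\frac{\rho(x/|x|)}{|x|}\Big)^{n-l}\Big|\,dx,
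\]
and in particular $0\le\gamma<1$. For $0<\eta\le\frac12$, the set of points where the integrand is at most $\eta$ lies between two dilates of $K'$ and has volume at most $C\eta$. Thus $|K\triangle K'|\le C\eta+\gamma\omega_n/\eta$, and optimizing in $\eta$ gives $|K\triangle K'|\le C\sqrt\gamma$.

Let $f_0=f/\|f\|_p$, and let $K''$ be the dilate of $K'$ of volume $\omega_n$, so that $|K'\triangle K''|=\gamma\omega_n$. For $A\in\mathcal P$ and $\mathcal E=\{\langle Ax,x\rangle\le1\}$, the Cauchy--Schwarz inequality gives
\[
|K''\triangle\mathcal E|=\omega_n\big\|f_0^p-[A]^{-n/2}\big\|_1\le2\omega_n\big\|f_0^{p/2}-[A]^{-n/4}\big\|_2.
\]
Therefore $\mathcal F_o(K)^2\le C(\gamma+d(f_0)^2)$. By Theorem \ref{thm:stab},
\[
\|Rf\|_n\le(1-\gamma)^{1/p}\big(1-c\,d(f_0)^2\big)\le1-c'\big(\gamma+d(f_0)^2\big)
\]
for some $c'=c'(n,l)>0$, and the claim follows.
\end{proof}

\end{document}
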